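# Infinitely many smooth structures on a closed aspherical 4-manifold, covered by standard and by small exotic ℝ⁴'s

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed aspherical topological 4-manifold with infinitely many smooth structures. Infinitely many of them have the standard $\mathbb R^4$ as universal cover, and even share a double cover. Infinitely many others have pairwise nondiffeomorphic small exotic $\mathbb R^4$'s as universal covers. The structures remain distinct after connected sum with arbitrary homotopy spheres. The manifold can be chosen orientable or nonorientable.

## 1. Introduction

### Previous results

Davis, Hayden, Huang, Ruberman and Sunukjian [DHHRS] used the reflection trick [Da] to construct the first exotic pairs of closed aspherical 4-manifolds. They conjecture that the universal covers of their pairs are not homeomorphic to $\mathbb R^4$, and ask whether the two covers are diffeomorphic [DHHRS, Remark 4.3]. Konno, Lin, Mukherjee and Muñoz-Echániz [KLMM] constructed exotic diffeomorphisms of closed aspherical 4-manifolds that stay exotic on the universal cover.

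Baykur [Ba] obtained arbitrarily large finite families of smooth structures, on aspherical manifolds that depend on the size of the family. He explains why the genus invariant used there cannot give an infinite family. He also asks whether any closed nonorientable 4-manifold, aspherical or not, has infinitely many smooth structures [Ba, Question 7].

An older problem of Gompf asks for exotic smoothings of $\mathbb R^4$ that cover compact smooth manifolds [Ki, Problem 4.79A]. Taylor [Ty] found smoothings that do not. Preprints of December 2026 announce exotic 4-spheres, including infinitely many [OA]. Conditionally on the proposed spheres, Verjovsky [Ve] obtains exotic $\mathbb R^4$'s covering connected sums such as $T^4\#S$.

### The theorem

An exotic $\mathbb R^4$ is *small* if each of its compact subsets embeds smoothly in the standard $\mathbb R^4$. Every prime is a divisor of $0$.

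**Theorem 1.** *There is a closed connected topological 4-manifold $M$, with universal cover homeomorphic to $\mathbb R^4$, that has smooth structures $M_{k,l}$ (for integers $k,l\ge0$) with the following properties.*

1. *The universal cover $\widetilde M_{0,l}$ is diffeomorphic to the standard $\mathbb R^4$.*
2. *For $k\geq1$, $\widetilde M_{k,l}$ is a small exotic $\mathbb R^4$. If $\widetilde M_{k,l}\cong\widetilde M_{k',l'}$, then $k$ and $k'$ have the same prime divisors.*
3. *Suppose $M_{k,l}\#S\cong M_{k',l'}\#S'$ for some homotopy 4-spheres $S,S'$. Then $k$ and $k'$ have the same prime divisors, and so do $l$ and $l'$.*
4. *There is a connected double cover of $M$ on which the lift of $M_{k,l}$ has diffeomorphism type independent of $l$.*

*The manifold $M$ can be chosen orientable or nonorientable.*

Here $\cong$ denotes diffeomorphism, with no condition on orientations. To my knowledge, each of the following consequences is new.

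- A closed aspherical 4-manifold can have infinitely many smooth structures, even modulo homotopy spheres. The nonorientable case answers Baykur's question.
- The standard $\mathbb R^4$ has infinitely many free, proper, cocompact smooth actions of one discrete group that are topologically conjugate but have pairwise nondiffeomorphic quotients.
- Infinitely many small exotic $\mathbb R^4$'s cover smoothings of a single closed manifold. This answers Gompf's problem unconditionally.

Nothing here depends on [OA]. Nor can small exotic covers be produced by summing a homotopy sphere with a manifold covered by the standard $\mathbb R^4$. The resulting cover is exhausted by homotopy balls, and a homotopy ball in $\mathbb R^4$ has standard interior [G3, §2].

### Method

We build a compact manifold $U$ with smooth structures $U_k$ that differ by surgery on one torus. Its boundary contains equally many knots called inputs and outputs. Attaching 2-handles along the outputs gives a 4-ball for every $k$. When $k=0$, the inputs bound smooth discs.

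Glue the outputs to the inputs and pass to the universal cover. For $k=0$, any finite connected union of copies of $U$ is completed to a ball by 2-handles lying in the neighbouring copies. So the cover has standard interior. For general $k$, a union of $s$ copies embeds in a closed manifold whose Seiberg–Witten invariants have greatest common divisor $k^s$. The cover therefore looks standard modulo a prime $p$ exactly when $p\mid k$. A second construction produces the parameter $l$, and the reflection trick makes the examples closed.

Several ideas come from earlier work.

- The thickened knot exterior in Lemma 5 is from Gompf's infinite order corks [G2].
- The use of null-homologous tori follows [FPS].
- The infinite process is modelled on Casson handles, especially their periodic and Stein versions [BG, G1].
- The invariant in Proposition 13 is a mod $p$ form of a criterion in [G3, §2].
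- Absorbing unwanted chambers into balls follows [DHHRS, KLMM].

## 2. Conventions and quoted results

Manifolds are smooth unless stated otherwise, and corners are smoothed. Knots in the boundary of a 4-manifold are oriented and framed. To *glue* two such knots is to identify their tubular neighbourhoods by the orientation-reversing diffeomorphism that matches cores and framings.

A *cap* for $c\subset\partial U$ is an embedding $D^2\times D^2\to U$ that meets $\partial U$ exactly in the framed neighbourhood $\nu c=\partial D^2\times D^2$. Caps may be smooth or topological. If a knot $\gamma$ is glued to $c$, a cap for $c$ becomes a 2-handle attached along $\gamma$.

We write $\Pi_r$ for a disc with $r$ holes and $\Sigma$ for a torus with one hole.

### Seiberg–Witten invariants

A *test manifold* is a closed connected oriented 4-manifold $Z$ with $b^+>1$. Let $d(Z)\ge0$ be the greatest common divisor of the integers $SW_Z(\mathfrak s)$, over all spin$^c$ structures $\mathfrak s$.

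**(S1)** If $Z$ is symplectic, then $d(Z)=1$ [Tb].

**(S2)** If $Z$ contains an embedded sphere or torus of positive square, then $d(Z)=0$. This follows from the adjunction inequality [KM; GS, §2.4].

**(S3)** $d(Z\#S)=d(Z)$ for every homotopy sphere $S$ [KMT].

**(S4)** Let $Z^\circ$ be compact and oriented, with boundary $T^3$ and $b^+>1$. For primitive $\gamma\in H_1(T^3)$, let $Z(\gamma)=Z^\circ\cup T^2\times D^2$, glued so that $\gamma$ bounds a disc. Fix a spin$^c$ structure on $Z^\circ$ whose first Chern class vanishes on $T^3$. With consistent sign conventions, the sum of $SW_{Z(\gamma)}$ over its extensions is a linear function of $\gamma$ [MMS].

### Fillings

A *filling* is a compact symplectic 4-manifold $(W,\omega)$ with a positive contact structure $\xi$ on $\partial W$ such that $\omega|_\xi>0$. Neither $W$ nor $\partial W$ need be connected. For a framed Legendrian knot, $tb$ denotes the contact framing minus the given framing.

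**(F1)** Any link can be made Legendrian by an isotopy supported near it. The $tb$ of a component can be lowered by any amount in the same way [Ge]. We pull back $\omega$ and $\xi$ by such isotopies, so that the link does not move.

**(F2)** Attaching a 1-handle, or a 2-handle along a Legendrian knot with $tb=1$, gives another filling. The contact structure is unchanged away from the attaching region [We; EH1; Ge, §6.5]. We call these *Weinstein handles*. By (F1), one can be attached along any knot, with any sufficiently negative framing.

**(F3)** Attach a 1-handle with its feet on disjoint Legendrian knots $c_1,c_2$. Their framed connected sum over the handle can be made Legendrian with $tb=tb(c_1)+tb(c_2)+1$. This is a local formula: in a front projection, the sum deletes two cusps [EH2].

**(F4)** Every filling embeds symplectically in a closed connected symplectic 4-manifold [El, Et]. (First connect the boundary by 1-handles.)

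**Lemma 2.** *Attach $\Pi_r\times D^2$ to a filling by gluing the components of $\partial\Pi_r\times0$, with their product framings, to disjoint Legendrian knots $c_0,\dots,c_r$. If $\sum tb(c_i)\ge1-r$, the result is a filling. The contact structure is unchanged away from these knots.*

*Proof.* Relative to its boundary, $\Pi_r$ has $r$ one-handles and one two-handle. So we are attaching $r$ four-dimensional 1-handles, followed by a 2-handle along $c_0\#\cdots\#c_r$. By (F3) this knot has $tb\geq1$. Apply (F1) and (F2). ∎

## 3. Blocks

A *block* is a compact oriented 4-manifold $U$ with two disjoint, possibly empty, framed links in $\partial U$, called the *outputs* and the *inputs*, such that:

- attaching 2-handles along the outputs gives a manifold $\overline U\cong B^4$;
- the inputs form a 0-framed unlink in $\partial\overline U$.

For example, $\Pi_r\times D^2$ is a block whose input is the outer boundary circle and whose outputs are the $r$ inner circles.

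**Lemma 3.** *Gluing an output of a block $U$ to an input of a different block $U'$ gives a block, with the remaining inputs and outputs.*

*Proof.* The ball $\overline{U'}$, with the chosen input as attaching circle, is a 2-handle. So attaching 2-handles along all remaining outputs gives $\overline U$. The other inputs of $U'$ form a 0-framed unlink inside a 3-ball in the free boundary of that 2-handle. This 3-ball misses the inputs of $U$. ∎

The next operation turns any knot into a possible input.

**Lemma 4 (doubling).** *Let $c$ be a framed knot in the boundary of an oriented 4-manifold $U$. One can attach a 1-handle inside $\nu c$, obtaining $U'$, and find disjoint framed knots $c',y$ in the modified region, such that:*

(a) *A 2-handle along $y$ cancels the 1-handle and turns $c'$ into a 0-framed unknot in a 3-ball in $\nu c$.*

(b) *If $c$ has a smooth (respectively topological) cap in $U$, then $c'$ has one in $U'$.*

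(c) *If $U$ is a filling and $c$ is Legendrian with $tb\geq0$, then $U'$ is a filling and $c'$ is Legendrian with $tb=1$.*

*Proof.* Take an annulus in $\nu c$ with core $c$ that realizes the framing. Call its boundary circles $c_+$ and $c_-$. Delete a thin band running across the annulus. Let $c'$ be the boundary of the remaining disc, framed by that disc.

Let $z$ be a small circle around the two strands of $c'$ that run across the annulus. Then $c'\cup z$ is the Bing double of $c$. Put a dot on $z$ to define the 1-handle, and let $y$ be a 0-framed meridian of $z$. This gives (a).

The knot $c'$ is the framed connected sum of $c_+$ and $c_-$ over the 1-handle. A cap for $c$ contains disjoint caps for $c_\pm$, and joining them through the handle gives (b).

For (c), lower $tb(c)$ to zero. Then $c_\pm$ can be taken to be Legendrian push-offs of $c$, each with $tb=0$. Apply (F3). ∎

We need two examples.

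**The block $\Theta$.** Let $J$ be the positive untwisted Whitehead double of the right-handed trefoil, with framing zero. It has a Legendrian representative with $tb=1$ [Ru, AM]. Its Alexander polynomial is $1$, so it has a topological cap in $B^4$ [FQ, §§9.3, 11.7]. Doubling $J\subset\partial B^4$ gives a block $\Theta$ with one input and one output. It is a filling, and its input has $tb=1$ and a topological cap.

**The block $\Sigma\times D^2$.** Take a Legendrian $S^1\times\mathrm{pt}\subset\partial(S^1\times B^3)$ with its contact framing. All framings of this knot are equivalent under diffeomorphisms of $S^1\times B^3$. So we may draw it as a 0-framed meridian of a dotted circle $z_1$.

Doubling gives the Borromean rings $a\cup z_1\cup z_2$, with dots on $z_1$ and $z_2$. This is the standard diagram of $\Sigma\times D^2$, in which $a=\partial\Sigma\times0$ has the product framing [GS]. Thus $\Sigma\times D^2$ is a filling with $tb(a)=1$. It is a block with input $a$, whose outputs are the 0-framed meridians $y_1,y_2$ of $z_1,z_2$.

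## 4. The switch

Let $T$ be a torus with trivial normal bundle and meridian $m$. Let $\lambda$ be a push-off of an essential simple curve on $T$. For any manifold containing $\nu T$, a subscript $k$ denotes the result of regluing $T^2\times D^2$ so that $m+k\lambda$ bounds a disc. Subscript $0$ gives the original manifold.

**Lemma 5.** *There are compact connected oriented 4-manifolds $E\subset\operatorname{int}W$, surgery data $(T,\lambda)$ in $\operatorname{int}E$, and a framed knot $\mu\subset\partial E$, such that:*

(a) *$W_1$ is a filling.*

(b) *$W_0$ contains an embedded sphere of positive square.*

(c) *$E_k\cong[-1,1]\times P$ for the exterior $P$ of a knot in $S^3$. Moreover, $E_k$ is a block with the single output $\mu$.*

(d) *$W\setminus E$ is simply connected.*

*Proof.* Choose curves $C_1,C_2$ on a Heegaard torus of $S^3$ that meet once and bound discs $\delta_1,\delta_2$ on opposite sides. Identify $\Sigma$ with a regular neighbourhood of $C_1\cup C_2$ in the torus, viewed as a disc with two bands. Let $O_i$ be a small circle around the band containing $C_i$. Let $u\subset\operatorname{int}\Sigma$ be parallel to $\partial\Sigma$. Then $u\cup O_1\cup O_2$ is the Borromean rings.

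Let $Y_0$ be the exterior of the unlink $O_1\cup O_2$, and let $Y_k$ be its $1/k$-surgery along $u$. Put $T=S^1\times u\subset S^1\times Y_0$, and let $\lambda$ be the longitude of $u$. The surgeries on $T$ give the manifolds $S^1\times Y_k$.

*(a)* The manifold $Y_1$ is the exterior of a Whitehead link, which is fibred. Choose an area-preserving monodromy that is the identity near the boundary. The area form induces a closed 2-form $\Omega$ on $Y_1$. Let $t$ be the fibration coordinate and $\theta$ the coordinate on $S^1$. Then
$$\omega=\pm\,d\theta\wedge dt+\Omega$$
is symplectic on $S^1\times Y_1$. Choose the sign to match the orientation.

On each boundary 3-torus, let $\phi$ be the coordinate along the boundary of the fibre. For one choice of sign, the form
$$d\phi+\cos\phi\,d\theta\pm\sin\phi\,dt$$
is a positive contact form. Its kernel is transverse to $\partial_\phi$, so $\omega$ is nondegenerate on it. Thus $S^1\times Y_1$ is a filling.

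The annulus $\delta_i\cap Y_0$ joins $C_i$ to a meridian $\mu_i$ of $O_i$. Choose distinct $\theta_0,\theta_1,\theta_2\in S^1$ and points $q_i\in\partial\nu O_i\setminus\mu_i$. Attach Weinstein handles along the four circles $\theta_i\times\mu_i$ and $S^1\times q_i$, and call the result $W'_1$.

Next attach Weinstein handles along generators of the fundamental groups of both components of $\partial W'_1$. This gives the filling $W_1$. The same framed attachments define $W'_k$ and $W_k$ for every $k$. Put $W=W_0$.

*(b)* Join $q_1$ to $q_2$ by an arc in $Y_0$ that crosses a splitting sphere once. The product of this arc with $S^1$, together with two handle cores, is a sphere in $W_0$. It meets the splitting sphere in $\theta_0\times Y_0$ transversely once, and that sphere has square zero.

Resolve its intersections with $j$ suitably oriented parallel copies of the splitting sphere. The result is still a sphere, and its square has increased by $2j$. Take $j$ large.

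*(c)* This is Gompf's construction [G2]. Put $Q=S^1\times\Sigma$ and $b_i=\theta_i\times C_i$. The annulus $\theta_i\times(\delta_i\cap Y_0)$ and a handle core form a disc $\hat\delta_i$ bounded by $b_i$. These two discs are disjoint. Consider the 2-complex
$$\Gamma=\big(S^1\times(C_1\cup C_2)\big)\cup\hat\delta_1\cup\hat\delta_2 .$$
It has a regular neighbourhood $E^+$ consisting of $[-1,1]\times Q$ and 2-handles attached along $\{1\}\times b_1$ and $\{-1\}\times b_2$.

View $E^+$ as a relative cobordism from $Q$ surgered along $b_2$ to $Q$ surgered along $b_1$. It has two critical points of index 2, lying over the disjoint solid tori $\nu b_2$ and $\nu b_1$. Exchange their order, keeping the product structure elsewhere. The middle level is now the manifold $P$ obtained from $Q$ by integral surgery on both curves.

Let $E\cong[-1,1]\times P$ be a product neighbourhood of this level. Then $T$ is a boundary-parallel torus in $\{0\}\times P$, and $E^+$ is $E$ with two 2-handles attached.

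The exterior of $b_1\cup b_2$ in $Q$ is the exterior of three disjoint coordinate circles in $T^3$. Since $T^3$ is 0-surgery on the Borromean rings, this is the Borromean exterior with meridians and longitudes exchanged. So $P$ is obtained from the Borromean exterior by two fillings whose slopes are reciprocals of integers. Two of the rings form an unlink, so $P$ is the exterior of a knot in $S^3$.

The $1/k$-surgery on $u$ can be performed by cutting along $\Sigma$ and regluing by a power of the Dehn twist about $u$. Hence $E_k$ is obtained by cutting $E$ along $\{0\}\times P$ and regluing by a diffeomorphism of $P$ that is the identity near $\partial P$. There is therefore a diffeomorphism $E_k\to E$ that is the identity on $[0,1]\times P$.

Let $\mu\subset\{\frac12\}\times\partial P$ be a meridian of the knot, with the product framing. Attaching a 2-handle to $E_k$ along $\mu$ gives $[-1,1]\times B^3$.

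*(d)* By general position, $\pi_1(W'_0\setminus\Gamma)\to\pi_1(W'_0)$ is onto. Its kernel is normally generated by the meridians of the four 2-dimensional strata of $\Gamma$.

A meridian of $\hat\delta_i$ is homotopic in the complement to the belt circle of a handle. A meridian of $S^1\times C_i$ is homotopic, within the level $\theta_0$, to a longitude of $O_i$. These loops lie in $\partial W'_0$. The group $\pi_1(W'_0)$ is also normally generated by boundary loops, namely the circle factor and the meridians of the $O_i$.

So the last set of handles makes $W\setminus\Gamma$, and hence $W\setminus E^+$, simply connected. The exterior of $E$ is obtained from that of $E^+$ by attaching two dual 2-handles, so it is simply connected too. ∎

Attaching further Weinstein 2-handles to $W$ preserves all four conclusions.

**Proposition 6.** *There are integers $n,r\geq1$, compact connected oriented 4-manifolds $N\subset W$, and surgery data $(T,\lambda)$ in $\operatorname{int}N$, with these properties.*

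(a) *Each $N_k$ is a block, with $n$ inputs and $n/r$ outputs. These framed knots do not depend on $k$, and their tubular neighbourhoods lie in $\partial W$.*

(b) *Each input has a smooth cap in $N_0$.*

(c) *The identity of $\partial N$ extends to a homeomorphism $N_0\to N_k$. The core torus of the surgery is null-homologous in $N_k$.*

(d) *$W_1$ is a filling. The inputs are Legendrian with $tb=0$, and the outputs are Legendrian with $tb\geq1-r$.*

(e) *$W_0$ contains an embedded sphere of positive square.*

*Proof.* Start with Lemma 5. We enlarge $N$ and $W$ several times without renaming them. All enlargements are away from $T$, so they are made for all $k$ at once.

*Step 1: a capped knot with $tb\geq0$.* Let $c\subset\partial W_1$ be a small Legendrian unknot whose contact framing is one less than its Seifert framing. In $W_0$, tube its trivial disc to a sphere of square $q>0$, obtaining a disc $\Delta$. Give $c$ the framing that extends over $\Delta$. This is the Seifert framing minus $q$, so $tb(c)=q-1\geq0$.

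Attach a Weinstein handle to $W$ along a meridian of $c$ lying outside $\nu c$.

*Step 2: the outputs.* The manifold $E$ has a handle decomposition with handles of index at most 2. By general position, isotope $\Delta$ rel boundary so that it meets $E$ in $j$ parallel copies of cocores of 2-handles. A finger move ensures that $j\geq1$. Set $N=E\cup\nu\Delta$.

The planar surface $\Delta\setminus\operatorname{int}E$ is built from collars of its $j$ inner boundary circles by adding $j-1$ bands. So $N_k$ is $E_k$ with $j-1$ one-handles attached.

Move $\mu$ off $\nu\Delta$. Choose framed knots $\gamma_1,\dots,\gamma_{j-1}\subset\partial N$, disjoint from $\mu$ and $\nu c$, that geometrically cancel those 1-handles. By Lemma 5(c), attaching 2-handles to $N_k$ along $\mu,\gamma_1,\dots,\gamma_{j-1}$ gives a ball.

By Lemma 5(d), $\pi_1(W\setminus N)$ is normally generated by a meridian of the connected surface $\Delta\setminus\operatorname{int}E$. The handle added in Step 1 kills this meridian, so $W\setminus N$ is simply connected. We can therefore join $\mu$ and the $\gamma_i$ to $\partial W\setminus\nu c$ by generically immersed annuli in the exterior of $N$.

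Push each double point off the outer end of an annulus by a finger move. The annuli become disjoint and embedded. Add their tubular neighbourhoods to $N$. This only adds collars to $N$, and it moves these framed knots into $\partial W$.

*Step 3: the input.* Double $c$, in both $N$ and $W$. By Lemma 4, $N_k$ is now a block with input $c'$ and outputs $\mu,\gamma_1,\dots,\gamma_{j-1},y$. The input has a smooth cap in $N_0$, and has $tb=1$ in the filling $W_1$.

*Step 4: topological triviality.* Make $\mu$ Legendrian. Glue it to the input of $\Pi_s\times D^2$, and glue a copy of $\Theta$ to each of the $s$ new outputs. Do this in both $N$ and $W$. By Lemma 3, $N_k$ remains a block. By Lemma 2, $W_1$ remains a filling if $s$ is large.

Consider the union of the thickened annulus for $\mu$, the piece $\Pi_s\times D^2$, and the topological caps in the copies of $\Theta$. It is a topological 2-handle attached to $E_k$ along the original framed knot $\mu$. By Lemma 5(c), its union with $E_k$ is a topological 4-ball in $N_k$.

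The boundary and the complement of this ball do not depend on $k$. Coning the identity of its boundary gives a homeomorphism $N_0\to N_k$ rel boundary. The ball contains the core torus, so (c) holds.

*Step 5: balancing.* Make all the outputs Legendrian, and choose $r\geq1$ so that each has $tb\geq1-r$. Let $n$ be $r$ times the number of outputs.

Lower $tb(c')$ to zero, and replace $c'$ by $n$ parallel Legendrian push-offs. They are parallel with respect to the given framing, so they form a 0-framed unlink in $\partial\overline{N_k}$. Each has $tb=0$ and a smooth cap in $N_0$. ∎

Let $U_k$ be obtained by gluing a copy of the block $\Pi_r\times D^2$ to each output of $N_k$. By Lemma 3, **$U_k$ is a block with $n$ inputs and $n$ outputs.**

Let $A$ be $U_0$ minus a thin open collar. By Proposition 6(c), we can fix homeomorphisms $U_0\to U_k$ that are the identity outside a compact subset of $\operatorname{int}A$. We use them to regard all the $U_k$ as smooth structures on one topological manifold.

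A copy of $A$ with the structure inherited from $U_k$ is called a *switch set to $k$*. Changing the setting of a switch changes the smooth structure of any manifold containing it, while the topological manifold stays fixed.

**Lemma 7.** *Let $Z_k$, for $k\geq0$, be test manifolds that differ only in the setting $k$ of one switch, embedded with either orientation.*

(a) *If a prime $p$ divides $k$, then $p\mid d(Z_k)$ if and only if $p\mid d(Z_0)$.*

(b) *If $d(Z_0)=0$, then $d(Z_k)=k\,d(Z_1)$.*

*Proof.* Let $Z^\circ$ be the exterior of the surgery torus. The core torus is null-homologous in $Z_k$, so $b^+(Z^\circ)=b^+(Z_k)$ and $H^2(Z_k)\to H^2(Z^\circ)$ is injective. For the same reason, every class in $H^2(Z_k)$ vanishes on $\partial Z^\circ$.

Thus each sum in (S4) has at most one term, and every invariant of $Z_k$ occurs in such a sum. So there are integers $\alpha_{\mathfrak s},\beta_{\mathfrak s}$, independent of $k$, with
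$$d(Z_k)=\gcd_{\mathfrak s}\,(\alpha_{\mathfrak s}+k\beta_{\mathfrak s}).$$
Both claims follow. ∎

**Lemma 8.** *Let $\mathcal Y'$ be a possibly empty filling, with a Legendrian link whose components have $tb\geq0$. Form $\mathcal Y$ from*
$$U_{k_1}\sqcup\dots\sqcup U_{k_s}\sqcup\mathcal Y'\qquad(k_i\geq0)$$
*by gluing some outputs to inputs, and some inputs or outputs to components of that link. Then $\mathcal Y$ embeds, preserving orientation, in a test manifold $Z$ with*
$$d(Z)=k_1\cdots k_s .$$
*For different $(k_1,\dots,k_s)$, the manifolds $Z$ differ only in the settings of the $s$ switches.*

*Proof.* By adding copies of $\Theta$ to $\mathcal Y'$, we may assume that every output is glued. Enlarge each $N_{k_i}$ to $W_{k_i}$, and first take all $k_i=1$.

The enlarged manifold is obtained from a disjoint union of fillings by attaching copies of $\Pi_r\times D^2$. Each is attached along one knot with $tb\geq1-r$ and $r$ knots with $tb\geq0$. Any direct gluing of an input to $\mathcal Y'$ amounts to attaching $\Pi_1\times D^2$ along two knots with $tb\geq0$. By Lemma 2, the result is a filling.

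Add two more disjoint copies of $W_1$, and apply (F4). Since $W_1$ is homeomorphic to $W_0$, the resulting closed manifold has $b^+>1$. It has $d=1$ by (S1).

If any of the $s$ switches is set to $0$, then $d=0$ by Proposition 6(e) and (S2), whatever the other settings are. Now apply Lemma 7(b) to one switch at a time. ∎

## 5. Two compact aspherical manifolds

### The manifold $V_k$

Form $V_k$ from $U_k$ by gluing the $i$-th output to the $i$-th input, for $i=1,\dots,n$.

**Proposition 9.** *The group $\pi_1V_k$ is free. The universal cover $\widetilde V_k$ consists of copies of $U_k$ glued along a tree. The union over any finite subtree is a block. Every compact subset of $\widetilde V_0$ lies in a smooth 4-ball.*

We call the union over a finite subtree a *finite piece*.

*Proof.* Take a copy of $U_k$ for each element $v$ of the free group on $x_1,\dots,x_n$. Glue the $i$-th output of copy $v$ to the $i$-th input of copy $vx_i$. This is a regular cover of $V_k$. Its finite pieces are blocks by Lemma 3.

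Let $k=0$. Each output of a finite piece is glued to an input of a copy of $U_0$ outside the piece. Different outputs lead to different copies, because the Cayley graph is a tree. The smooth caps in those copies are therefore disjoint 2-handles, and they complete the piece to a ball.

So the cover is contractible for $k=0$, and hence for every $k$. ∎

### The manifold $X_l$

We first construct an auxiliary piece $G$. For some large $e$, attach Weinstein handles to $\Sigma\times D^2$ along $y_1$ and $y_2$, both with framing $-2e$. This gives a filling $G^+$ in which $tb(a)=1$.

Adding a local double point to a disc changes the framing induced by its normal bundle by $\pm2$, and both signs are possible. Add $e$ double points to each handle core so that the induced framing becomes $0$. Let $G\subset G^+$ be the union of $\Sigma\times D^2$ and neighbourhoods of the two immersed cores.

Equivalently, write the ball $\overline{\Sigma\times D^2}$ as $(\Sigma\times D^2)\cup H_1\cup H_2$, where $H_i$ is the 2-handle on $y_i$. Then $G$ is obtained from this ball by plumbing each $H_i$ to itself $e$ times. Its universal cover $\widetilde G$ is a tree of copies of the ball, plumbed to one another.

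**Claim.** *The union of the balls in any finite subtree of $\widetilde G$ is a block with no outputs, whose inputs are the lifts of $a$.*

*Proof.* Add the balls one at a time. A new ball meets the previous union in a neighbourhood of a cocore of one of its handles $H_i$. This cocore is the standard disc bounded by the unknot $z_i$.

The rest of the new ball is therefore $S^1\times B^3$, attached along the product of $S^1$ with a disc in $\partial B^3$. This is a collar on a solid torus, so the union is still a ball. Since $a\cup z_i$ is an unlink, the new lift of $a$ is a 0-framed unknot in a 3-ball in the free boundary of this collar. ∎

Now form $X_l$ from $U_l$ as follows.

- Glue each output to the knot $a$ in a separate copy of $G$.
- Let $\mathcal E$ be another copy of $\Sigma\times D^2$, and give $\partial\Sigma\times0$ the product framing plus one. Glue this knot to the first input of $U_l$.

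**Proposition 10.**

(a) *Every compact subset of $\widetilde X_l$ lies in a smooth 4-ball.*

(b) *$\pi_1X_l$ is the free product of $\mathbb Z^2$ and a free group, and $U_l$ lifts to $\widetilde X_l$. The factor $\mathbb Z^2$ is the fundamental group of a torus $F$ of square $+1$ that is smoothly embedded in $X_0$.*

(c) *$X_l$ embeds, preserving orientation, in a test manifold with $d=l$.*

(d) *$X_l$ has a connected double cover whose diffeomorphism type rel boundary is independent of $l$.*

*Proof.* Map $X_l$ to a wedge of $T^2$ and circles. The map collapses $U_l$, sends $\mathcal E$ to $\Sigma/\partial\Sigma=T^2$, and uses one circle for each plumbing. Pull back the universal cover of the wedge.

The resulting cover of $X_l$ is a tree of copies of $U_l$, of $\widetilde G$, and of the $\mathbb Z^2$-cover of $\mathcal E$, glued along solid tori. The cover of $\mathcal E$ is exhausted by products of $D^2$ with large squares with holes. These are blocks whose outputs are the lifts of $\partial\Sigma$, since attaching 2-handles along those lifts gives a disc bundle over a disc.

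A compact subset of the cover of $X_l$ thus lies in a finite tree of blocks. Add the copies of $U_l$ glued to any unused outputs of the $\mathcal E$-blocks. Then add a ball of $\widetilde G$ at each unused output of a copy of $U_l$. By Lemma 3 we obtain a block with no outputs, which is a ball.

So this cover is contractible. This proves (a) and identifies $\pi_1X_l$. For the rest of (b), let $F$ be the union of $\Sigma\times0\subset\mathcal E$ and the core of a smooth cap for the first input. Our choice of framing makes its square $+1$.

With that framing, $\partial\Sigma\times0\subset\partial\mathcal E$ has $tb=0$. Enlarge each $G$ to $G^+$ and apply Lemma 8 to get (c).

For (d), map $\mathbb Z^2$ to $0\in\mathbb Z/2$ and every plumbing loop to $1$. The double cover contains two copies of $U_l$, labelled $1$ and $2$. Each $G$ is covered by two balls with the same labels. The two copies of $H_1$ are plumbed to each other, as are the two copies of $H_2$.

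Since any two Borromean rings form an unlink, $a$ has a smooth cap in $(\Sigma\times D^2)\cup H_i$ for either $i$. In the balls labelled $i$, use the cap through $H_i$. All these caps are disjoint. They complete the two copies of $U_l$ to disjoint copies of the ball $\overline{U_l}$.

By Cerf's theorem [Ce], $\overline{U_l}\cong\overline{U_0}$ rel boundary. This proves (d). ∎

## 6. The closed manifolds

Let $C_{k,l}=V_k\natural X_l$. These are smooth structures on one topological manifold $C$, and they agree near $\partial C$.

Choose a smooth flag-no-square triangulation of $\partial C$ [PS]. Let $\Lambda$ be the right-angled Coxeter group with one generator for each vertex and one commutation relation for each edge. Let $\mathcal D=\bigcup_{w\in\Lambda}wC$ be the Davis manifold, obtained by reflecting $C$ in the dual 3-cells. We use three known facts.

**(D1)** $\Lambda$ acts smoothly, properly and cocompactly on $\mathcal D$. The manifold $\mathcal D$ is exhausted by finite unions of chambers $\mathcal D_j$, each obtained from the previous one by attaching a chamber along a 3-disc. Each $\mathcal D_j$ is diffeomorphic to the boundary sum of its chambers, by a map that is the identity outside collars of their boundaries [Da; DHHRS, §3; KLMM, Proposition 2.2]. In particular, $\pi_1\mathcal D$ is the free product of the chamber groups.

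**(D2)** $\Lambda$ has torsion-free finite-index subgroups $\Lambda_0$ with $\mathcal D/\Lambda_0$ orientable, and others with $\mathcal D/\Lambda_0$ nonorientable. For the first, take the commutator subgroup. For the second, adjoin to it a product of five distinct generators [Ba, Lemma 3].

**(D3)** $\Lambda$ contains no subgroup isomorphic to $\mathbb Z^2$ [Mo].

Fix either kind of subgroup $\Lambda_0$. Put $M=\mathcal D/\Lambda_0$, and let $M_{k,l}$ be the smooth structure induced by $C_{k,l}$.

The switches in copies of $V$ are set to $k$, and those in copies of $X$ are set to $l$. We call them $V$-switches and $X$-switches. By Propositions 9 and 10, their preimage in any cover of $M$ is a locally finite disjoint union of switches.

**Lemma 11.**

(a) *$\widetilde M_{0,l}\cong\mathbb R^4$. Every compact subset of $\widetilde M_{k,l}$ embeds smoothly in $\mathbb R^4$.*

(b) *Let $A$ be a $V$-switch in $\widetilde M_{k,l}$. Every relatively compact open set containing $A$ embeds in a finite piece of $\widetilde V_k$, by a map that carries $A$ identically onto a switch.*

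(c) *Let $\widehat M$ be the cover of $M_{k,l}$ corresponding to the fundamental group of one copy of $X$, and lift that copy to $\widehat M$. Every relatively compact open set containing the lifted torus $F$ embeds in $X_l$, by a map that is the identity on $F$.*

*Proof.* A compact subset of $\widetilde M_{k,l}$ lies in one component of the preimage of some $\mathcal D_j$. By (D1), this component is the universal cover of $\mathcal D_j$. It is therefore a boundary sum, along a tree, of copies of $\widetilde V_k$ and $\widetilde X_l$ with either orientation.

By Propositions 9 and 10, the compact set lies in a finite boundary sum of balls and finite pieces. Every summand is a block, so it embeds in a ball by attaching 2-handles away from the summing discs. Doing this to all summands gives an embedding in $\mathbb R^4$. Doing it to all summands except the one containing $A$, and absorbing the balls into a collar, gives (b).

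For (c), the corresponding cover of $\mathcal D_j$ has one summand $X_l$, and its other summands are universal covers. The same argument applies.

When $k=0$, Proposition 9 lets us enlarge the finite pieces to balls inside $\widetilde V_0$ itself. So $\widetilde M_{0,l}$ is an increasing union of smooth balls, each in the interior of the next. By the disc theorem, the regions between consecutive balls are products. Hence $\widetilde M_{0,l}\cong\mathbb R^4$. ∎

In particular, $M$ is aspherical and $\pi_1M$ is torsion-free. The next lemma adapts [DHHRS, Lemma 5.3].

**Lemma 12.** *Every subgroup $H\cong\mathbb Z^2$ of $\pi_1M$ is conjugate into the fundamental group of one of the copies of $F$.*

*Proof.* Suppose that $H$ has nontrivial image in $\Lambda_0$. By (D3) the image is infinite cyclic. So there are commuting elements $1\ne g\in\pi_1\mathcal D$ and $h\in\pi_1M$, where $h$ maps to an element $w\in\Lambda_0$ of infinite order.

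For a finite set $I\subset\Lambda$, let $\mathcal N_I\le\pi_1\mathcal D$ be the normal closure of the chamber groups not indexed by $I$. Choose $I$ so that $g$ lies in the free product of the factors indexed by $I$. Then $g\notin\mathcal N_I$, while $g\in\mathcal N_{I'}$ whenever $I'\cap I=\varnothing$.

Choose $j$ with $w^jI\cap I=\varnothing$. Conjugation by $h^j$ fixes $g$ and carries $\mathcal N_I$ onto $\mathcal N_{w^jI}$. This is a contradiction.

Thus $H\le\pi_1\mathcal D$. This group is a free product of infinite cyclic groups and the groups of the copies of $F$. The Kurosh subgroup theorem finishes the proof. ∎

## 7. Two invariants for each prime

Fix a prime $p$. The embeddings in the following definitions are smooth and need not preserve orientation.

**Definition.** A smooth 4-manifold $R$ is *$p$-fragile* if its underlying topological manifold has a second smooth structure $R'$, equal to $R$ outside a compact set $K$, with the following property. Every relatively compact open set $L\subset R$ containing $K$ embeds in a test manifold $Z$ such that
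$$p\nmid d(Z)\quad\text{and}\quad p\mid d(Z').$$
Here $Z'$ is obtained from $Z$ by replacing the smooth structure on $L$ with that of $R'$.

This property depends only on the diffeomorphism type of $R$.

**Proposition 13.** *$\widetilde M_{k,l}$ is $p$-fragile if and only if $p\nmid k$.*

*Proof.* Suppose $p\nmid k$. Let $K$ be one $V$-switch, and define $R'$ by resetting it to $0$. By Lemma 11(b), any $L$ embeds in a finite piece made of $s$ copies of $U_k$, for some $s$. Lemma 8 gives $Z$ with $d(Z)=k^s$ and $d(Z')=0$.

Now suppose $p\mid k$, and let any $R'$ and $K$ be given. By Lemma 11(a), there is a ball $B$, smooth in the structure $\widetilde M_{0,l}$, whose interior contains $K$ and every $V$-switch that meets $K$. Only finitely many $V$-switches meet $\partial B$, and they are disjoint from $K$. Choose $L$ to contain $B$ and these switches.

Consider any embedding of $L$ in a test manifold $Z$. In both $Z$ and $Z'$, reset to $0$ the $V$-switches that meet $\partial B$. By Lemma 7(a), this does not affect whether $p$ divides $d(Z)$, or whether it divides $d(Z')$.

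After the resetting, $\partial B$ is a smooth 3-sphere in both manifolds, and they agree outside the topological ball $B$. So each is the connected sum of one fixed manifold with a homotopy sphere. By (S3) they have the same value of $d$.

Hence $p\mid d(Z)$ if and only if $p\mid d(Z')$, for every embedding of this $L$. So $\widetilde M_{k,l}$ is not $p$-fragile. ∎

**Definition.** A smooth 4-manifold is *$p$-visible* if it has a connected cover $\widehat M$ and a continuous map $f:T^2\to\widehat M$ with the following property. Every relatively compact open set $L\supset f(T^2)$ embeds in a test manifold $Z$ such that $p\nmid d(Z)$ and $f_*[T^2]$ has positive square in $Z$.

This too is a diffeomorphism invariant.

**Proposition 14.** *$M_{k,l}$ is $p$-visible if and only if $p\nmid l$.*

*Proof.* If $p\nmid l$, take $f$ to be the inclusion of $F$, and combine Lemma 11(c) with Proposition 10(b) and (c).

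Suppose that $p\mid l$ and that $(\widehat M,f)$ satisfies the definition. Then $f_*[T^2]\neq0$ in $H_2(\widehat M)$, since otherwise the class would already vanish in some $L$.

It follows that $f$ is injective on $\pi_1$. Indeed, a torsion-free proper quotient of $\mathbb Z^2$ is trivial or infinite cyclic. Since $\widehat M$ is aspherical, a map with such an image factors up to homotopy through a circle.

By Lemma 12, the projection of $f$ to $M$ is homotopic to a finite covering of a copy of $F$. Lifting the homotopy, we find that $f$ is homotopic to a covering of a component $\widehat F$ of the preimage of that copy. Thus $\widehat F$ is a compact embedded torus, and $f_*[T^2]$ is a nonzero multiple of $[\widehat F]$.

Choose $L$ to contain this homotopy and every $X$-switch that meets $\widehat F$. Let $Z\supset L$ be as in the definition, and reset those switches to $0$. By Lemma 7(a), we still have $p\nmid d(Z)$. But $\widehat F$ is now a smooth torus of positive square, which contradicts (S2). ∎

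**Proof of Theorem 1.** Part 1 is Lemma 11(a).

The same lemma shows that every $\widetilde M_{k,l}$ is homeomorphic to $\mathbb R^4$, and that its compact subsets embed in $\mathbb R^4$. By Proposition 13, its diffeomorphism type determines the prime divisors of $k$. If $k\geq1$, some prime does not divide $k$, so $\widetilde M_{k,l}\not\cong\widetilde M_{0,l}\cong\mathbb R^4$. This proves part 2.

For part 3, suppose that a smooth structure is changed in the interiors of a locally finite family of disjoint topological balls with smooth boundaries. This does not affect the embedding property in either definition. Given $L$, enlarge it to contain the balls that meet it, embed the larger set in $Z$, and make the same changes in $Z$. By (S3), the value of $d$ is unchanged. In the case of fragility, change $R'$ only in the balls that miss $K$, and add the other balls to $K$.

By Freedman's theorem [FQ], connected sum with a homotopy sphere changes $M$ and each of its covers in exactly this way. So Propositions 13 and 14 hold for $M_{k,l}\#S$ as well. This proves part 3.

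For part 4, extend the homomorphism $\pi_1X\to\mathbb Z/2$ of Proposition 10(d) by zero on $\pi_1V$. This defines a connected double cover of $C_{k,l}$ whose diffeomorphism type rel boundary is independent of $l$. Pull it back by the folding retraction $M\to C$.

The resulting connected double cover of $M$ is a union of copies of the double cover of $C$. The diffeomorphisms of these copies can be taken to be the identity near their boundaries, so they fit together. ∎
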